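\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\an}[1]{[\![#1]\!]}
\renewcommand{\Im}{\mathrm{Im}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\rd}{\partial}
\newcommand{\lmb}{\lambda}
\newcommand{\sgm}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bfB}{\mathbf B}
\newcommand{\bfD}{\mathbf D}
\newcommand{\bfN}{\mathbf N}
\newcommand{\calD}{\mathcal D}
\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
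\newcommand{\calS}{\mathcal S}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pfstep}[1]{\vspace{.5em} \noindent {\bf #1.} }

\begin{document}

\title{Finite time blow-up for the Maxwell-Klein-Gordon equation in six and more space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth solutions of the mass-less Maxwell-Klein-Gordon equation (MKG) on $\bbR^{1+d}$ are global when $d \leq 4$. We prove that for every $d \geq 6$ there are smooth compactly supported data whose solution breaks down in finite time. The singularity is the limit of an infinite cascade. A large real free wave is exponentially unstable along its timelike nodal hypersurfaces. The unstable mode emits a real wave of much higher frequency, which we focus into a smaller and stronger copy of the original wave. An excision and gluing argument, based on a strong localization estimate for the unstable mode, makes the solution an exact free wave again after each step. The dimension $d=5$ is left open.
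\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
We work on the Minkowski space $\bbR^{1+d}$, with coordinates $(t,x)$, inner product $\brk{\cdot,\cdot}$ of signature $(-,+,\ldots,+)$ and wave operator $\Box = -\rd_t^2+\Delta$. The \emph{Maxwell-Klein-Gordon system} couples a complex scalar field to electromagnetism. Its conserved energy is positive, and the question of this paper is whether it can nevertheless form singularities. Section~\ref{subsec:background} recalls the system, and Section~\ref{subsec:main} contains the result and an outline of the proof.

\subsection{The Maxwell-Klein-Gordon system on $\bbR^{1+d}$} \label{subsec:background}
The unknowns are a real 1-form $A$ and a complex function $\phi$. With $\bfD_\mu = \rd_\mu + iA_\mu$ and $F = \ud A$, the equations are
\begin{equation} \label{eq:MKG} \tag{MKG}
\rd^\mu F_{\nu\mu} = \Im(\phi \overline{\bfD_\nu \phi}), \qquad \bfD^\mu \bfD_\mu \phi = 0.
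\end{equation}
They are invariant under the gauge transformations $(A,\phi) \mapsto (A - \ud \theta, e^{i\theta}\phi)$. An \emph{initial data set} is a quadruple $(a,e,f,g)$, standing for the values of $(A_j, F_{0j}, \phi, \bfD_t\phi)$ at the initial time, which satisfies the \emph{Gauss equation}
\begin{equation} \label{eq:gauss}
\rd^j e_j = \Im(f \overline{g}).
\end{equation}
In the temporal gauge $A_0=0$, the system is semilinear and symmetric hyperbolic in $(A,\phi,F,\bfD\phi)$. Hence smooth data have a smooth local solution, which is unique up to gauge and depends continuously on the data in each domain of dependence.

Under the scaling $(A,\phi) \mapsto \ell^{-1}(A,\phi)(\cdot/\ell)$, the conserved energy
\[
\frac12 \int \sum_{\mu<\nu} |F_{\mu\nu}|^2 + \sum_\mu |\bfD_\mu\phi|^2 \, \ud x
\]
is multiplied by $\ell^{d-4}$. Thus \eqref{eq:MKG} is energy critical for $d=4$ and \emph{energy supercritical} for $d \geq 5$.

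\subsection{Main results and ideas} \label{subsec:main}
Global regularity for arbitrary data in the critical dimension was proved by Oh-Tataru \cite{OT1, OT2, OT3} and by Krieger-L\"uhrmann \cite{KL}. We show that it fails from dimension six on.

\begin{theorem}[Finite time blow-up] \label{thm:main}
Let $d \geq 6$. There exist $T_\ast<\infty$ and a smooth, compactly supported initial data set on $\bbR^d$ for which \eqref{eq:MKG} has no smooth solution on $[0,T_\ast]\times\bbR^d$, in any gauge. The energy of the data can be taken arbitrarily small.
\end{theorem}

The proof starts from the fact that $(A,\phi) = (0,\lmb^2 u)$ solves \eqref{eq:MKG} for every real free wave $u$ and every $\lmb$. Where $u \neq 0$, the fields $A$ and $\Im\,\phi$ have the large mass $\lmb^2|u|$ and are stable. Along a timelike component of $\{u=0\}$, which we call a \emph{wall}, they have a mode of width $\lmb^{-1}$ which grows at the rate $\lmb$. We repeat the following three steps.
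\begin{itemize}
\item[{\it Step 1.}] Excite this mode with an exponentially small seed, so that its amplitude is $\eps\lmb$, with $\eps \ll 1$, when the wall leaves a given backward light cone. The instability saturates only outside the cone, where it is irrelevant.
\item[{\it Step 2.}] The mode emits a real wave of amplitude $\eps^2\lmb$ and thickness $\lmb^{-1}$, which travels along the cone and gains a factor $\lmb^{(d-1)/2}$ by focusing at the vertex. Rescale this wave to unit size. Its amplitude becomes
\begin{equation} \label{eq:gain}
\eps^2 \lmb^{(d-5)/2} \cdot \lmb^2,
\end{equation}
which for $d \geq 6$ can be much larger than the original amplitude $\lmb^2$.
\item[{\it Step 3.}] Remove everything except a real free wave from a neighborhood of the vertex.
\end{itemize}

There are two main obstacles. The first is that the new wave must again have suitable walls. The emitted waves are superpositions of real exponentials, and each wall contributes only one sign. We use a sum of three exponentials with signs $(+,-,+)$. Its two walls can be made to emit three beams with these signs, which a Lorentz transformation returns to the original configuration.

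The second obstacle is that any error is amplified exponentially at the next step. Removing the error in Step 3 changes the initial data, and solving backward in time costs a factor $e^{C\lmb}$. The error must therefore be smaller than $e^{-M\lmb}$ for an arbitrarily large $M$, which is beyond the accuracy of asymptotic expansions. We instead solve an exact equation near the wall, prove analytic bounds in the tangential directions, and deduce that the unstable fields cannot penetrate the region where they are massive. This gives Proposition~\ref{prop:emission}. Step 3 is then an excision and gluing of initial data in the manner of \cite{OT1}.

\begin{remark}
We do not settle the case $d=5$. There \eqref{eq:gain} is a loss by the factor $\eps^2$, and the argument does not close.
\end{remark}

\subsection{Other works on the Maxwell-Klein-Gordon and related equations}
For $d=2,3$, global regularity is due to Moncrief \cite{Mo} and Eardley-Moncrief \cite{EM}; finite energy data in $d=3$ were treated by Klainerman-Machedon \cite{KM}. The large data results for $d=4$ build on the small energy theorem of Krieger-Sterbenz-Tataru \cite{KST}. For $d\geq 6$, Rodnianski-Tao \cite{RT} proved global regularity for data of small critical Sobolev norm, and remarked that a large data result is unlikely. Theorem~\ref{thm:main} confirms this in every dimension covered by their theorem.

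For defocusing supercritical equations, blow-up was obtained by Tao \cite{Tao} for specially designed wave systems, by Merle-Rapha\"el-Rodnianski-Szeftel \cite{MRRS} for Schr\"odinger equations, and by Shao-Wei-Zhang \cite{SWZ1, SWZ2} for wave equations with high powers. The work closest to ours in its consequences is that of Cadiot-Ionescu-Palasek \cite{CIP}, who gave a computer-assisted proof of blow-up for the real equation $\Box w = w^3$ in dimensions at least $9$. A solution of this equation on $\bbR^{1+(d-1)}$ gives a solution of \eqref{eq:MKG} with $\phi = A_d = w$, so their theorem implies blow-up for \eqref{eq:MKG} when $d\geq 10$. Our proof uses neither a self-similar profile nor a computer.

Several of our ingredients come from elsewhere. The instability of a wall is a version of the decay of the \emph{sphaleron}, familiar in physics \cite{KlM, BS}, and our gauge is that of 't~Hooft \cite{tH}. Building a singularity from layers, each of which amplifies a tiny seed of the next, is an idea from fluid mechanics; see C\'ordoba-Mart\'inez-Zoroa-Zheng \cite{CMZ}, and Alp\"oge-Buckmaster-Coiculescu \cite{ABC} and Zheng \cite{Zh} for schemes which modify the initial data at each step. We also use approximate solutions of high order as in Grenier \cite{Gr}, and Alinhac's ghost weight \cite{Al}.

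\subsection{The structure of the paper}
Section~\ref{sec:prelim} fixes the gauge and proves a perturbation lemma with exponential loss. In Section~\ref{sec:emission} we state Proposition~\ref{prop:emission}, which describes the wave emitted by one wall. In Section~\ref{sec:cascade} we construct the cascade and prove Theorem~\ref{thm:main}, assuming this proposition. Its proof occupies Sections~\ref{sec:approx} and \ref{sec:estimates}.

\section{Preliminaries} \label{sec:prelim}
\subsection{Notation and conventions}
We take $d=6$, except in Section~\ref{subsec:pf-main}. Points of $\bbR^{1+6}$ are denoted by $p=(t,x)$, and $J^\pm(S)$ are the causal future and past of a set $S$. Sobolev norms are taken in space-time, or on a time slice in the case of Cauchy data. A function is \emph{Gevrey} if $|\rd^\alpha g| \leq C^{|\alpha|+1}\alpha!^{3/2}$. We fix a Gevrey cutoff $\vartheta$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$.

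The parameter $\lmb$ is large compared with all other constants, and $o(1)$ refers to $\lmb\to\infty$. We write $\pp$ for any quantity bounded by $\exp(C\lmb^{1/4})$, with $C$ independent of $\lmb$. In statements made for all Sobolev indices $s$, the constants and the lower threshold for $\lmb$ may depend on $s$. Only finitely many $s$ are needed to construct the solutions.

\subsection{The gauge}
Write $\phi = \sgm + i\chi$, $\Psi = (\chi, A)$ and $U = (\sgm,\Psi)$. Given an external current $j$, consider the system
\begin{equation} \label{eq:red}
\left\{
\begin{aligned}
\Box \sgm &= \calN(\sgm,\Psi) := (\brk{A,A} - \chi^2)\sgm + 2\brk{A,\ud\chi}, \\
\Box \Psi &= \sgm^2\Psi - 2\bfB(\ud\sgm)\Psi + (\brk{A,A}\chi, \chi^2 A) + (0,j),
\end{aligned}
\right.
\end{equation}
where $\bfB(\xi)(\chi,A) = (\brk{A,\xi}, \chi\xi)$. It is invariant under Lorentz transformations, scaling, and $\phi\mapsto-\phi$. Let
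\[
G = \rd^\mu A_\mu + \sgm\chi .
\]
Direct computation shows that \eqref{eq:red} is equivalent to
\begin{equation} \label{eq:red-G}
\bfD^\mu\bfD_\mu\phi = iG\phi, \qquad \rd^\mu F_{\nu\mu} - \Im(\phi\overline{\bfD_\nu\phi}) = \rd_\nu G - j_\nu .
\end{equation}
Taking the divergence gives $\Box G = |\phi|^2 G + \rd^\mu j_\mu$. So if $j$ is divergence free, the condition $G=0$ propagates in both time directions. Solutions with $G=0$ and $j=0$ solve \eqref{eq:MKG}. By \eqref{eq:red-G}, when $j=0$ the condition $\rd_t G = 0$ on a time slice is the Gauss equation
\begin{equation} \label{eq:gauss2}
\rd^k(\rd_t A_k - \rd_k A_0) = \chi\rd_t\sgm - \sgm\rd_t\chi - A_0|\phi|^2 .
\end{equation}
To solve it we use Bogovski\u{\i}'s operator (\cite{Bo}; see \cite[Section 4.1]{OT1}). If $h$ is smooth, has integral zero and is compactly supported in an open annulus, this operator produces a smooth vector field with divergence $h$, supported in the annulus, whose $H^s$ norm is at most $C_s\nrm{h}_{H^s}$.

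\subsection{A perturbation lemma}
Define
\[
\mm(U) = |\Psi| + (|\rd\sgm| + |\rd\Psi| + |\sgm\Psi|)^{1/2},
\]
which scales like an inverse length. Let $\mu(t)$ be piecewise monotone with a bounded number of pieces, and $\pp^{-1}\leq\mu\leq\pp$. We say that $\mu$ \emph{controls} $U$ on a set if, on that set,
\begin{equation} \label{eq:control}
|\Psi|\leq\mu, \qquad |\rd\Psi| + |\sgm\Psi| \leq \mu^2, \qquad |\rd\sgm| \leq \mu(|\sgm|+\mu).
\end{equation}
This holds in particular if $\mm(U)\leq\mu$. We call $\Gamma = \int\mu\,\ud t$ the \emph{exponent}.

In the next lemma, $\calD$ is a solid backward light cone truncated by a spacelike hyperplane, its \emph{base}. We assume that $\calD$ has \emph{distortion} at most $\pp$. This means that it is the image of $\{|x|\leq 1-t,\ t \geq 0\}$ under an affine map which, together with its inverse, has norm at most $\pp$.

\begin{lemma} \label{lem:pert}
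There is an absolute constant $C_0$ with the following property. Let $\alpha>0$ be fixed, and call a function \emph{small} if all its Sobolev norms are at most $\pp e^{-\alpha\lmb}$. Let $U$ be smooth on $\calD$ with $\nrm{U}_{H^{20}}\leq\pp$. Consider one of the following problems.
\begin{enumerate}
\item $U$ solves \eqref{eq:red} up to a small error. We seek the exact solution $U+V$ with the same data on the base.
\item $U$ solves \eqref{eq:red}, and $S$ is a compact set away from the lateral boundary. We make a small change, supported in $S$, either to $j$ or to the Cauchy data on a time slice near which all derivatives of $U$ are bounded by $\pp$. We seek the solution $U+V$ backward in time, with $V$ supported in $J^-(S)$.
\end{enumerate}
Suppose that $U$ is controlled on $\calD$ in case (1), or on $\calD\cap J^-(S)$ in case (2), with exponent $\Gamma \leq \alpha\lmb/C_0$. Then $V$ exists and is smooth, and $\nrm{V}_{H^{20}}\leq\pp e^{-\alpha\lmb/2}$. If $s\geq 20$ and $\nrm{U}_{H^s}\leq\pp$, then
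\begin{equation} \label{eq:tame}
\nrm{V}_{H^{s+1}} \leq \pp e^{-\alpha\lmb/2}(1+\nrm{U}_{H^{s+1}}).
\end{equation}
\end{lemma}

\begin{proof}
For $V=(\varrho,Y)$, the linearized system with source $f = (f_0,f_1)$ has the form
\begin{equation} \label{eq:lin}
\begin{aligned}
\Box\varrho &= O(|\Psi|^2)\varrho + O(|\sgm\Psi|+|\rd\Psi|)Y + O(|\Psi|)\rd Y + f_0, \\
(\Box-\sgm^2+2\bfB(\ud\sgm))Y &= O(|\sgm\Psi|)\varrho + O(|\Psi|)\rd\varrho + O(|\Psi|^2)Y + f_1 .
\end{aligned}
\end{equation}
Let $E(t) = \int |\rd V|^2 + \sgm^2|Y|^2+\mu^2|V|^2\,\ud x$. In both problems the boundary fluxes have the good sign. By \eqref{eq:control}, $E^{1/2}$ grows at a rate at most $c_0\mu$, with $c_0$ absolute, apart from the source and a factor $\pp$ due to the variation of $\mu$. Let $w(t) = \exp(-c_0|\int\mu\,\ud t|)$, the integral being taken from the starting time. Then, up to the contribution of the data,
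\begin{equation} \label{eq:lin-basic}
\nrm{w(V,\rd V)}_{L^2}\leq\pp\nrm{wf}_{L^2}.
\end{equation}

Apply $k$ derivatives to \eqref{eq:lin}. The commutators are of the form $\rd^\beta g\,\rd^\gamma V$, with $g$ a polynomial in $(U,\rd U)$, $1\leq|\beta|\leq k$ and $|\beta|+|\gamma|\leq k+1$. Suppose that $\nrm{U}_{H^s}\leq\pp$ and $k\leq s$. If $|\beta|\leq s-5$, then $|\rd^\beta g|\leq\pp$, and the term is bounded by the weighted norm of one order less. Otherwise $|\gamma|\leq 5$. In that case we put $\rd^\gamma V$ in $L^\infty$, using the estimate for $k\leq 8$, in which only terms of the first kind occur. By induction on $k$, the linear solution operator loses at most $\pp e^{2c_0\Gamma}(1+\nrm{U}_{H^{k+1}})$ from $H^k$ to $H^{k+1}$. The point is that the exponential factor does not depend on $k$.

The nonlinear terms are polynomial in $(U,V)$ and at most linear in $\rd V$. With $C_0=8c_0$, the contraction principle in $H^{20}$ gives $V$, which is smooth by persistence of regularity. The bound \eqref{eq:tame} follows by induction on $s$, since in the nonlinear terms the top order derivatives of $V$ have coefficients of size $\pp e^{2c_0\Gamma-\alpha\lmb}$ and can be absorbed.
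\end{proof}

\section{Emission from a wall} \label{sec:emission}
In this section we use coordinates $(t,x_1,y)$, with $y\in\bbR^5$, which are adapted to one wall. The model is the free wave
\[
u_0 = e^{t+x_1}-e^{t-x_1}.
\]
For $L\geq 10$ let
\[
Q = \{|t|,|x_1|,|y|\leq 2L\}, \qquad S=\{-L-1\leq t\leq -L,\ |x_1|\leq 1,\ |y|\leq 1\}.
\]
We consider cones whose vertex is near a distant point $p_\ast=(R,x_\ast)$, where $x_\ast=(R,0)$. Put
\[
r=|x-x_\ast|, \qquad v=t-R+r, \qquad \calK_h=\{v\leq h\}, \qquad \ell_\omega(p)=t-R+\omega\cdot(x-x_\ast)
\]
for $\omega\in\mathbb S^5$. On $Q$, the function $v$ converges to $t-x_1$ as $R\to\infty$. Let $\mathcal C\subset\mathbb S^5$ be the cap of radius $1/(10R)$ centered at $(-1,0)$.

\begin{proposition}[Emission and focusing] \label{prop:emission}
For each $L\geq10$ there is $\eta>0$ such that the following holds. Let $R\geq 1/\eta$. Let $u$ be a real free wave which is holomorphic and satisfies $|u-u_0|\leq\eta$ on the complex $1$-neighborhood of $Q$. Then there is a smooth function $\kappa:\mathcal C\to[1,2]$, with $|\nabla\kappa|\leq C(L)R$, which has the following property. Let $b$ be a real Gevrey function supported in $\mathcal C$, and set
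\begin{equation} \label{eq:rho-star}
\rho_\ast(p)=\lmb^3\int b(\omega)^2 e^{2\lmb\kappa(\omega)\ell_\omega(p)}\,\ud\omega .
\end{equation}
Then for every $M\geq1$ and all large $\lmb$ there are smooth $j$, $\rho$, $\Psi$ on $\calK_{M/\lmb}$ such that:
\begin{enumerate}
\item The current $j$ is divergence free and supported in $S$. The pair $(\rho,\Psi)$ is supported in $J^+(S)$, and $\Psi$ is supported in $Q\cap\{t\leq1\}$. All Sobolev norms of $(j,\rho,\Psi)$ are $O(\lmb^C)$, and on $\{t\leq-L\}$ they are $O(\lmb^Ce^{-2\lmb})$.
\item For $t\geq1$ we have $\Box\rho=0$. In $Q$, the pair $(\lmb^2u+\rho,\Psi)$ solves \eqref{eq:red} with current $j$, up to an error whose Sobolev norms are $O(\lmb^Ce^{-M\lmb})$.
\item For $t\leq1$ we have $|\Psi|^2+|\rd\Psi|+|(\lmb^2u+\rho)\Psi|+|\rd\rho|=o(\lmb^2)$. For $t\geq1$,
\[
|\rd(\rho-\rho_\ast)|\leq o(1)\,\lmb^4(1+\lmb|t-R|)^{-5/2}.
\]
\item There is a real polynomial $P$ with $\Box P=0$ such that the Sobolev norms of $\rho-P$ on $\calK_{M/\lmb}\cap\{|p-p_\ast|\leq M/\lmb\}$ are $O(\lmb^Ce^{-M\lmb})$. Moreover $P-\rho_\ast=o(\lmb^3)$ on the complex ball $\{|p-p_\ast|\leq M/\lmb\}$.
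\end{enumerate}
The bounds are uniform in $u$, for $R$ in a bounded range and $b$ in a bounded Gevrey family.
\end{proposition}

The essential feature is that $M$ is arbitrary. The proof is given in Sections~\ref{sec:approx} and \ref{sec:estimates}.

\section{The cascade} \label{sec:cascade}
In this section the vertex is the origin, so that $\calK_h=\{t+|x|\leq h\}$. The constants are chosen in the order
\[
L,\ \gamma_0,\quad \eta,\quad D,\quad \theta,\quad C_1,\quad T,\quad \eta_1,\quad K,\quad M,\quad \lmb .
\]
Here $L$ and $\gamma_0$ are absolute and $\eta=\eta(L)$ comes from Proposition~\ref{prop:emission}. The numbers $\gamma_0,\theta,\eta_1$ are small, and $L,D,C_1,T,K,M$ are large.

\subsection{The induction statement}
\begin{definition}
A \emph{template} is a free wave $\overline u=u_1-u_2+u_3$ with $u_i(p)=\int e^{\xi\cdot p}\,\ud\nu_i(\xi)$. Here $\nu_1,\nu_2,\nu_3$ are positive measures on the cone of null covectors, of masses $1$, $e^{2D}$, $e^{3D}$. The measure $\nu_i$ is supported within distance $\theta$ of a null covector $\xi_i$, and $\xi_1,\xi_2,\xi_3$ lie within $10^{-3}$ of
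\begin{equation} \label{eq:standard}
\ud t+\ud x_1,\qquad \ud t+\ud x_2,\qquad \ud t-\ud x_1 .
\end{equation}
\end{definition}

\begin{definition}
Let $\calD$ be the cone $\calK_1$ truncated by a base lying in $\{t\leq-T-1\}$. A \emph{$\lmb$-stage} is a smooth solution $U$ of \eqref{eq:red} on $\calD$, with $j=0$ and $G=0$, such that:
\begin{enumerate}
\item[(S1)] For $t\geq-T$ we have $U=(\lmb^2u,0)$. On the complex ball of radius $3T$, the wave $u$ is holomorphic and differs from a template by at most $\eta_1$.
\item[(S2)] There are finitely many $\ell_n\geq1$ and $\gamma_n>0$, $n \geq 1$, with $\sum\gamma_n\leq\gamma_0\lmb$ and
\[
\mm(U)\leq C_1\lmb(1+|t|)^{-5/4}+\sum_n\gamma_n\ell_n^{-1}(1+|t|/\ell_n)^{-5/4}.
\]
\item[(S3)] The norm $\nrm{U}_{H^{20}}$ and the distortion of $\calD$ are at most $\exp(\lmb^{1/4})$.
\end{enumerate}
\end{definition}

The sum in (S2) accounts for the earlier steps of the cascade.

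\begin{proposition}[Induction step] \label{prop:step}
Let $U$ be a $\lmb$-stage, with $\lmb$ large. There are coordinates $p'=\lmb_\ast\Lambda p$, with $\lmb_\ast\approx_D\lmb$ and $\Lambda$ a Lorentz transformation of norm $O_D(1)$, and a solution $U'$ which, transformed to these coordinates, is a $K\lmb$-stage. Its domain is contained in $\calD$ and has the same base hyperplane. If $s\geq20$ and $\nrm{U}_{H^s}\leq\pp$, then
\begin{equation} \label{eq:step}
\nrm{U'}_{H^{s+1}}\leq\lmb^{C_s}(1+\nrm{U}_{H^{s+1}}),\qquad
\nrm{U'-U}_{H^{s+1}(t\leq-T)}\leq\pp e^{-c\lmb}(1+\nrm{U}_{H^{s+1}}).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:step}}
\hfill

\pfstep{Step 1. The two walls}
For $i=1,2$, consider the past null ray from the origin on which $\xi_i\cdot p=0$. Let $p_i$ be the point of this ray where the $i$-th and $(i+1)$-st terms of
\[
e^{\xi_1\cdot p}-e^{2D+\xi_2\cdot p}+e^{3D+\xi_3\cdot p}
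\]
cancel. For the covectors \eqref{eq:standard} we have $p_1=(-2D,2De_1)$ and $p_2=(-D,De_2)$, and in general the points differ from these by at most $D/10$. At $p_i$, the remaining term is smaller than the other two by a factor $e^{-D/2}$.

Choose local coordinates centered at $p_i$, using a Lorentz transformation and a dilation bounded by absolute constants, in which $\xi_{i+1}=\ud t+\ud x_1$ and $\xi_i=\ud t-\ud x_1$. The vertex becomes a point $p_\ast$ as in Section~\ref{sec:emission}, with $R\approx D$. Near $Q$, the wave $\lmb^2u$ becomes
\[
(-1)^i\lmb_i^2\Big(u_0+O_L\big(e^{-D/2}+\theta D+\eta_1\big)\Big),\qquad \lmb_1\approx\lmb,\quad\lmb_2\approx e^D\lmb .
\]
Hence Proposition~\ref{prop:emission} applies with parameter $\lmb_i$, after the symmetry $\phi\mapsto-\phi$ if $i=1$. Let $Q_i$ and $S_i$ be the corresponding sets. They lie in $\{t>-T\}$. The points $p_1$, $p_2$ are spacelike separated by a distance $\approx D\gg L$, so $Q_1$ and $Q_2$ are causally unrelated.

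\pfstep{Step 2. The next template}
Each wall provides the null covectors $2\lmb_i\kappa(\omega)\,\ud\ell_\omega$, $\omega\in\mathcal C$. Let $\zeta_2$ be the covector at the center of the first cap. Let $\zeta_1$ be the covector at the center of the second cap, and let $\zeta_3$ come from a direction in the second cap at angle $\beta$ from the center. Then $\zeta_2$ is parallel to $\xi_1$ and $\zeta_1$ is parallel to $\xi_2$, so
\[
\brk{\zeta_1,\zeta_2}\approx-\lmb_1\lmb_2,\qquad
\brk{\zeta_3,\zeta_2}=(1+O_L(D\beta))\brk{\zeta_1,\zeta_2},\qquad
\brk{\zeta_1,\zeta_3}\approx-\lmb_2^2\beta^2 .
\]
We choose $\beta\approx e^{-D/2}$ such that $\brk{\zeta_1,\zeta_3}=2\brk{\zeta_1,\zeta_2}$. For large $D$ this direction lies well inside the cap. With $\lmb_\ast^2=-\brk{\zeta_1,\zeta_2}$, the Gram matrix of the $\zeta_i/\lmb_\ast$ is then as close as we wish to that of \eqref{eq:standard}. So there are coordinates $p'=\lmb_\ast\Lambda p$, with $\Lambda$ orthochronous and of norm $O_D(1)$, in which the $\zeta_i$ are within $10^{-3}$ of \eqref{eq:standard}. We write $\calK'_h=\{t'+|x'|\leq h\}$.

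For the first wall, let $b$ be a narrow Gevrey bump at the direction of $\zeta_2$. For the second, let $b$ be a sum of two such bumps with disjoint supports, at the directions of $\zeta_1$ and $\zeta_3$. We choose the widths depending on $D$ and $\theta$, and then the three heights, so that in the new coordinates the total emitted wave is
\begin{equation} \label{eq:new-template}
\rho_\ast^{(2)}-\rho_\ast^{(1)}=(K\lmb)^2\,\overline u'
\end{equation}
with $\overline u'$ a template. The heights stay bounded as $\lmb \to \infty$, because $\lmb^3/\lmb_\ast\approx_D\lmb^2$. The measures defining $\overline u'$ do not depend on $K$, and they have bounded density with respect to the direction of $\xi$. Integrating over this direction in $\mathbb S^5$ gives
\begin{equation} \label{eq:template-decay}
|\rd\overline u'|^{1/2}\leq\tfrac14C_1(1+|t'|)^{-5/4}\quad\hbox{on }\calK_3',
\end{equation}
for some $C_1=C_1(D,\theta)$. This fixes $C_1$.

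\pfstep{Step 3. A solution with external currents}
For $M$ large, the cone $\calK'_3\subset\calK_1$ lies in the domain of both applications of Proposition~\ref{prop:emission}. Let $j_1$, $j_2$ be the two currents, and let $U^{\mathrm{app}}$ be the sum of $U$ and the two perturbations $(\rho,\Psi)$. Since $Q_1$ and $Q_2$ are causally unrelated, the perturbations do not interact. Thus $U^{\mathrm{app}}$ solves \eqref{eq:red} with current $j_1+j_2$, up to an error $O(\lmb^Ce^{-cM\lmb})$ which vanishes for $t\leq-T$.

By part (3) of Proposition~\ref{prop:emission}, together with \eqref{eq:new-template}, \eqref{eq:template-decay} and (S2), in the new coordinates we have
\begin{equation} \label{eq:new-majorant}
\mm(U^{\mathrm{app}})\leq\tfrac12C_1K\lmb(1+|t'|)^{-5/4}+\sum_n\gamma'_n(\ell'_n)^{-1}(1+|t'|/\ell_n')^{-5/4},\qquad\sum_n\gamma_n'\leq C(D)C_1\lmb .
\end{equation}
Indeed, each term on the right of (S2), including the first, is bounded in the new coordinates by a term of the same form, with $\ell$ multiplied by $\lmb_\ast$ and $\gamma$ by $C(D)$. The contribution of the regions near the walls is $o(\lmb)$ in the old coordinates, and is absorbed by the first of these terms.

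In particular, in either system of coordinates $U^{\mathrm{app}}$ is controlled with an exponent at most $C_2\lmb$, where $C_2$ \emph{does not depend on $M$}. We take $M\gg C_0C_2$ and apply Lemma~\ref{lem:pert}(1) on $\calK_3'\cap\{t\geq-T\}$. This gives an exact solution $U^{\mathrm f}$ with current $j_1+j_2$, which equals $U$ for $t\leq-T$ and satisfies
\begin{equation} \label{eq:Uf}
\nrm{U^{\mathrm f}-U^{\mathrm{app}}}_{H^s}\leq\pp e^{-cM\lmb}\quad\hbox{for all }s .
\end{equation}
Since the currents are divergence free, $G=0$.

\pfstep{Step 4. Removal of the currents}
The current $j_i$ has size $\lmb^Ce^{-2\lmb_i}$. To remove it by Lemma~\ref{lem:pert}(2), we need an exponent at most $2\lmb_i/C_0$ on $J^-(S_i)$. On this set $U^{\mathrm f}-U$ is exponentially small, so it suffices to control $U$. All constants $C$, $c$ in this step are absolute.

For $t\leq-T$ we use (S2), which contributes at most $C(C_1T^{-1/4}+\gamma_0)\lmb$.

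For $t\geq-T$ we use (S1). Let $t_i$ be the largest value of $t$ on $S_i$. On $S_i$, each of the three positive functions $\lmb^2u_k$ is at most $C\lmb_i^2e^{-L}$. These functions decrease toward the past. Since the supports of the $\nu_k$ point in separated directions, along any past causal direction at least two of the functions decrease exponentially. Hence on $J^-(S_i)$ the second largest of them is at most $C\lmb_i^2e^{-L}e^{-c(t_i-t)}$. The largest is at most $|\sgm|+\lmb^2\eta_1$ plus twice the second largest. As $|\rd u_k|\leq Cu_k$, we obtain
\[
|\rd\sgm|\leq C\big(|\sgm|+\lmb_i^2e^{-L}e^{-c(t_i-t)}+\lmb^2\eta_1\big).
\]
So $\mu=C(1+\lmb_ie^{-L/2}e^{-c(t_i-t)/2}+\lmb\eta_1^{1/2})$ controls $U$ in this region. The total exponent is at most
\[
C\lmb_i\big(e^{-L/2}+\gamma_0+C_1T^{-1/4}+T\eta_1^{1/2}\big)+CT .
\]
This is less than $\lmb_i/C_0$ by the choice of $L$, $\gamma_0$, $T$ and $\eta_1$.

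Removing $j_1$ and then $j_2$, we obtain a solution $U^{\mathrm e}$ on $\calD\cap\calK_3'$ with $j=0$ and $G=0$. It equals $U^{\mathrm f}$ outside $J^-(S_1\cup S_2)$.

\pfstep{Step 5. Excision and gluing}
We now work in the new coordinates. Let $P_1$, $P_2$ be the polynomials from part (4) of Proposition~\ref{prop:emission}, and write the free wave $\lmb^2u+P_2-P_1$ as $(K\lmb)^2u'$. The first summand has size $O(\lmb)$ after rescaling. So by \eqref{eq:new-template}, for $M$ large, $u'-\overline u'=o(1)$ on the complex ball of radius $3T$. Put $U^\natural=((K\lmb)^2u',0)$. By \eqref{eq:Uf}, all Sobolev norms of $U^{\mathrm e}-U^\natural$ on $\calK_3'\cap\{t'\geq-T-2\}$ are at most $\pp e^{-cM\lmb}$.

The templates form a compact family of nonzero entire functions. Hence there is a point with $t'=t_0\in[-T-1,-T]$ and $\frac43\leq t'+|x'|\leq\frac53$ at which $|u'|$ is bounded below independently of $\lmb$. On the slice $\{t'=t_0\}$, use a cutoff to interpolate between the data of $U^\natural$ near $\calK_1'$ and the data of $U^{\mathrm e}$ outside $\calK_2'$. The resulting error in \eqref{eq:gauss2} is compactly supported in the annulus between the two cones, and has size $\pp e^{-cM\lmb}$. We correct it as follows.
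\begin{itemize}
\item Add to $\rd_t\chi$ a multiple of a bump near the chosen point, so that the error has integral zero.
\item Remove the remaining error by adding to $\rd_tA_k$ the vector field given by Bogovski\u{\i}'s operator.
\item Define $\rd_tA_0$ by the condition $G=0$.
\end{itemize}
The new data satisfy $G=\rd_tG=0$ and agree with those of $U^\natural$ in $\calK_1'$. Their difference from the data of $U^{\mathrm e}$ is supported in $\calK_2'$ and has size $\pp e^{-cM\lmb}$.

Since $M\gg C_0C_2$, Lemma~\ref{lem:pert}(2) solves \eqref{eq:red} backward from these data down to the base. We restrict this solution to $\calK_1'$, continue it by $U^\natural$ for $t'\geq t_0$, and call the result $U'$.

\pfstep{Step 6. Completion of the proof}
Property (S1) holds by construction. The difference $U'-U^{\mathrm{app}}$ is exponentially small in $H^{20}$, while the right side of \eqref{eq:new-majorant} is at least $\pp^{-1}$. So $\mm(U')$ is bounded by twice the right side of \eqref{eq:new-majorant}. This gives (S2), provided that $2C(D)C_1\leq\gamma_0K$.

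The $H^{20}$ norm and the distortion have grown at most by a factor $\lmb^C$. Since $\lmb^C\exp(\lmb^{1/4})\leq\exp((K\lmb)^{1/4})$, we have (S3). Finally, for $t\leq-T$ the solution was changed only by three applications of Lemma~\ref{lem:pert}(2). Thus \eqref{eq:step} follows from \eqref{eq:tame} and part (1) of Proposition~\ref{prop:emission}. \qed

\subsection{Proof of Theorem~\ref{thm:main}} \label{subsec:pf-main}
Fix a template $\overline u$ whose measures have bounded density with respect to the direction of $\xi$. We may assume that $C_1$ was chosen so that $\overline u$ also satisfies \eqref{eq:template-decay}. For large $\lmb_0$, the pair $U_0=(\lmb_0^2\overline u,0)$ is a $\lmb_0$-stage on $\calK_1\cap\{t\geq-T-1\}$. By Proposition~\ref{prop:step} we obtain $K^k\lmb_0$-stages $U_k$ for all $k$. We write them in the original coordinates. All of them are smooth solutions of \eqref{eq:MKG} on the closed cone $\calD_\infty=\calK_0\cap\{t\geq-T-1\}$.

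Let $\lmb=K^k\lmb_0$. The product of the factors $(K^i\lmb_0)^{C_s}$ over $i\leq k$ is $\exp(O_s(\log^2\lmb))\leq\pp$. Hence the first bound in \eqref{eq:step} and induction on $s$ give $\nrm{U_k}_{H^s}\leq\pp$ for all $s$. By the second bound, the data of $U_k$ converge in $C^\infty$ on the base of $\calD_\infty$, which is a closed ball. On the other hand, (S1) gives
\begin{equation} \label{eq:diverge}
|\phi_k(0)|\geq(K^k\lmb_0)^2\to\infty .
\end{equation}
For $d>6$, we regard $U_k$ as independent of the additional variables and set the additional components of $A$ to zero. The same statements then hold on the corresponding cone in $\bbR^{1+d}$.

Suppose that the limiting data had a smooth solution on the closed cone. By continuous dependence in the temporal gauge, the gauge invariant quantity $|\phi_k(0)|$ would converge. This contradicts \eqref{eq:diverge}.

It remains to extend the limiting data from the ball $\{|x|\leq r_0\}$, where $r_0=T+1$. Take any smooth extension supported in $\{|x|<2r_0\}$, and let $h$ be the error in \eqref{eq:gauss}. Subtract from $e$ the radial field $|x|^{1-d}\int_{r_0}^{|x|}h(rx/|x|)\,r^{d-1}\,\ud r$, cut off inside the shell $2r_0<|x|<3r_0$. The error is now compactly supported in this shell, where $f=g=0$. We cancel it by taking $f$ supported in the shell and equal to $1$ on the support of the error, and $g$ purely imaginary.

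After a time translation this proves the theorem with $T_\ast=T+1$. The energy is made small by scaling. \qed

\section{Approximate solutions near a wall} \label{sec:approx}
We return to the notation of Section~\ref{sec:emission} and begin the proof of Proposition~\ref{prop:emission}. Throughout,
\[
\eps=\lmb^{-1/4}.
\]

\subsection{Adapted coordinates}
Let $W=\{u=0\}$ be the wall and $\mathsf n=\ud u/\brk{\ud u,\ud u}^{1/2}$ its unit conormal. We construct a normal coordinate $z$ in which the mass term is exactly that of a harmonic oscillator, and a time function $\tau$ which measures the growth of the unstable mode. Let $\tau_0=2\sqrt2(e^{t/2}-1)$.

\begin{lemma} \label{lem:coords}
If $\delta=\delta(L)$ and then $\eta$ are small enough, there are uniformly Gevrey functions $z$, $\tau$ on $Q$ with the following properties.
\begin{enumerate}
\item $\ud z$ is spacelike, $\rd_1z>0$, $W=\{z=0\}$, and $z-x_1$ is locally constant for $|x_1|\geq1$. The form $\ud\tau$ is timelike, and $|\tau-\tau_0|\leq\delta/100$.
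\item Let $\Omega=\brk{\ud z,\ud z}^{1/2}$. In the strip $\{|z|\leq\delta\}$ we have $u=\Omega z$ and $\brk{\ud z,\ud\tau}=0$. On $W$ we have $\brk{\ud\tau,\ud\tau}=-\Omega^2$.
\item In the strip there are solutions $\varphi_\pm=\tau\mp z+O(z^2)$ of $\brk{\ud\varphi,\ud\varphi}=0$. The ratio $\varphi_+/v$ lies between two positive constants.
\end{enumerate}
\end{lemma}

\begin{proof}
For $q\in W$ we solve for a curve $p(\varsigma)=q+\int_0^\varsigma\nu$, where $\nu(\varsigma)$ is the unit vector in the direction of $\int_0^1\nabla u(p(\varsigma\varsigma'))\,\ud\varsigma'$. For small $|\varsigma|$ this is a contraction in a space of holomorphic functions, and $(\varsigma,q)$ are coordinates near $W$. The signed length of $\int_0^\varsigma\nabla u$ has derivative $\brk{\nu,\nabla u}=\rd_\varsigma u$, so this integral equals $u\nu$. It follows that $\rd_\varsigma\brk{u\nu,\rd_qp}=\rd_qu$. Therefore $\mathsf q=\int_0^\varsigma u$ satisfies $\nabla\mathsf q=u\nu$. The function $z=\mathrm{sgn}(\varsigma)\sqrt{2\mathsf q}$ is analytic, and $z\nabla z=u\nu$. This gives $u=\Omega z$, and $\Omega^2=\brk{\ud u,\ud u}^{1/2}$ on $W$.

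On $W$, solve the eikonal equation $\brk{\ud\tau,\ud\tau}=-\Omega^2$ for the induced metric, with $\tau=0$ on $W\cap\{v=0\}$. In the limiting case $u=u_0$, $v=t-x_1$, the solution is $\tau_0$. For small $\eta$, the method of characteristics gives a nearby analytic solution on all of $W\cap Q$. We extend $\tau$ to be constant along the curves $p(\varsigma)$. Then $\tau-\tau_0=O(\eta+z^2)$, and we interpolate between $\tau$ and $\tau_0$ in $\{\delta\leq|z|\leq2\delta\}$.

To extend $z$, we replace it by $\psi_1(z)+\psi_2(x_1)$, with $\psi_1,\psi_2$ Gevrey and nondecreasing. Here $\psi_1$ is the identity near $0$ and is eventually constant. The function $\psi_2$ vanishes near $0$, becomes strictly increasing before $\psi_1(z)$ becomes constant, and eventually has slope $1$. The new differential is spacelike, since $\ud z$ and $\ud x_1$ are almost parallel near $W$. We take $\delta$ so small that $z$ is unchanged in $\{|z|\leq2\delta\}$.

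Finally, $\varphi_\pm$ are the two solutions of the eikonal equation which equal $\tau$ on $W$. The set $\{\varphi_+=0\}$ is the null hypersurface through $W\cap\{v=0\}$ which enters $\{z>0\}$ in the future, so it is $\{v=0\}$.
\end{proof}

Along the generator of $\{v=0\}$ with direction $\omega=(x-x_\ast)/r$, the covector $\ud\varphi_+$ is constant. We define $\kappa$ by
\[
\ud\varphi_+=\kappa(\omega)\,\ud\ell_\omega .
\]
It is close to $\sqrt2$ and uniformly analytic as a function of the point of $W$, so $|\nabla\kappa|\leq C(L)R$.

Let $H\gg M$ be a constant to be chosen. We work in the region
\[
\calR=Q\cap\Big(\{\tau\leq0\}\cup\big(\calK_{H/\lmb}\cap\{\tau\leq\delta/8\}\big)\Big),
\]
with functions supported in $J^+(S)$. These supports stay away from $\rd Q$, and the rest of the boundary of $\calR$ is an outflow boundary. Since $\varphi_+\leq CH/\lmb$ in $\calK_{H/\lmb}$, Lemma~\ref{lem:coords}(3) gives
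\begin{equation} \label{eq:z-tau}
z\geq\tau/2-CH/\lmb\quad\hbox{in }\calR\cap\{\tau\geq0\}.
\end{equation}

\subsection{The local system and the norms}
In $\calR$ we solve the \emph{local system} for $(\rho,\Psi)$. It consists of $\Box\rho=\calN(\sgm,\Psi)$ and the second equation of \eqref{eq:red}, where now
\[
\sgm=\lmb^2\Omega z+\rho .
\]
In the strip it is the same as \eqref{eq:red} for $(\lmb^2u+\rho,\Psi)$.

We use the coordinates $(t,z,y)$, and write $Z=(\rd_t,\rd_y)$ for the derivatives at fixed $z$. Then
\begin{equation} \label{eq:P}
\calP:=\Omega^{-2}\Box=\rd_z^2+g_1Z\rd_z+g_2Z^2+g_3\rd,
\end{equation}
where the $g_i$ stand for Gevrey coefficients. The matrix $\bfB(\mathsf n)$ has the eigenvalues $\pm1$ on $(1,\pm\mathsf n)$, and $0$ on the pairs $(0,A)$ with $A$ tangential. We express $\Psi$ in a Gevrey frame on $Q$ which diagonalizes $\bfB(\mathsf n)$ on $W$, and call the constant diagonal matrix $\beta$. After division by $\Omega^2$, the linear part of the equation for $\Psi$ is
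\begin{equation} \label{eq:normal-form}
\calP\Psi-\lmb^4z^2\Psi+2\lmb^2\beta\Psi+g_4\rd\Psi+(g_5+\lmb^2zg_6)\Psi .
\end{equation}
Note that $Z$ commutes with $\rd_z^2-\lmb^4z^2+2\lmb^2\beta$.

Let $n=\lfloor H\lmb\rfloor$ and $a=a(\tau)=H\lmb^{-1}e^{-C_\ast(\tau+3)}$, where $C_\ast=C_\ast(L)$ will be fixed in Lemma~\ref{lem:linear}. With $c_\alpha=a^{|\alpha|}/\alpha!$, define pointwise
\[
|f|_m=\Big(\sum_{|\alpha|\leq m}c_\alpha^2|Z^\alpha f|^2\Big)^{1/2},\qquad\an f=\sum_{|\alpha|\leq n}c_\alpha|Z^\alpha f| .
\]
Then $|gf|_m\leq\an g|f|_m$ for $m\leq n$. Since $an^{1/2}\to0$, a Gevrey function satisfies $\an g\leq|g|+Ca$, with $C$ independent of $H$. For $s\geq10$ we set
\[
\nrm f_s=\sum_{k\leq s}\big\Vert w^{-1}|\rd_z^kf|_{n-k}\big\Vert_{L^2(\calR)},\qquad w=e^{\lmb\min(\tau,0)} .
\]
The weights vary by bounded factors on balls of radius $\lmb^{-1}$. In each term of Leibniz's formula, one of the two factors can take four more derivatives. So Sobolev's inequality gives
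\begin{equation} \label{eq:algebra}
\nrm{fg}_s\leq\lmb^C\nrm f_s\nrm g_s,\qquad|f|_{n-4}\leq\lmb^Cw\nrm f_s .
\end{equation}

\subsection{The expansion}
In the strip, let $q\in W$ be the foot of the gradient line of $z$ through a given point, and let $\zeta=\lmb z$. The current will be
\[
j_\nu=\rd^\mu\big(\mathsf F\,(\rd_\mu\tau\,\rd_\nu z-\rd_\mu z\,\rd_\nu\tau)\big),\qquad\mathsf F=\eps\lmb\,\mathsf f(q)\,e^{\lmb\tau-\zeta^2/2}\vartheta(z/\delta),
\]
where $\mathsf f$ is Gevrey and supported well inside $S$. It is divergence free by antisymmetry. It has size $\lmb^Ce^{-2\lmb}$, because $\tau\leq-2$ for $t\leq-L$.

\begin{lemma} \label{lem:wkb}
There is a choice of $\mathsf f$, independent of $\lmb$, with the following property. For all $N$ and $s$ there is a pair $(\rho^{\mathrm a},\Psi^{\mathrm a})$, supported in $J^+(S)\cap\{|z|\leq\delta\}$, which solves the local system up to an error of norm $\nrm\cdot_s\leq\lmb^{-N}$. In $\calR$ it satisfies
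\begin{equation} \label{eq:wkb-bounds}
\begin{aligned}
\an{\Psi^{\mathrm a}}+\lmb^{-1}\an{\rd\Psi^{\mathrm a}}&\leq C\eps\lmb\,w\,e^{-4|\zeta|},\\
\an{\rho^{\mathrm a}}+\lmb^{-1}\an{\rd\rho^{\mathrm a}}&\leq C\eps^2\lmb\cdot
\begin{cases}e^{2\lmb\tau},&\tau\leq0,\\e^{c\lmb v},&\tau\geq0.\end{cases}
\end{aligned}
\end{equation}
The leading term of $\rho^{\mathrm a}$ in $0<z<\delta/2$, away from $W$, is $\lmb^{1/2}Be^{2\lmb\varphi_+}$, where
\begin{equation} \label{eq:B-cone}
B=\Big(\frac\pi{\kappa(\omega)r}\Big)^{5/2}b(\omega)^2\quad\hbox{on }\{v=0\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\calS$ be the space of functions of $\zeta$ all of whose derivatives decay faster than any exponential. Let $h$ be smooth, with $h=0$ on $(-\infty,0]$ and $h=1$ on $[1,\infty)$. We take finite sums
\begin{align*}
\Psi^{\mathrm a}&=\vartheta(z/\delta)\,\lmb\sum_{k\geq1\text{ odd}}\ \sum_{m\geq0}\eps^k\lmb^{-m}e^{k\lmb\tau}Y_{km}(\zeta,q),\\
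\rho^{\mathrm a}&=\vartheta(z/\delta)\,\lmb\sum_{k\geq2\text{ even}}\ \sum_{m\geq0}\eps^k\lmb^{-m}\Big(e^{k\lmb\tau}X_{km}(\zeta,q)+\sum_\pm h(\pm\zeta)e^{k\lmb\varphi_\pm}B^\pm_{km}(z,q)\Big),
\end{align*}
where $X_{km}$, $Y_{km}$ are Gevrey in $q$ with values in $\calS$. The amplitudes $B_{km}^\pm$ solve the transport equations
\begin{equation} \label{eq:transport}
2k\brk{\ud\varphi_\pm,\ud B^\pm_{km}}+k(\Box\varphi_\pm)B^\pm_{km}+\Box B^\pm_{k,m-1}=0,
\end{equation}
so they are determined by their values on $W$.

\pfstep{Step 1. The hierarchy}
We substitute, ignoring the cutoff for the moment. Every term not accounted for by \eqref{eq:transport} contains a factor in $\calS$, either a profile or a derivative of $h$. In these terms we put $z=\zeta/\lmb$, and expand the coefficients and $e^{k\lmb(\varphi_\pm-\tau)}=e^{\mp k\zeta}e^{O(\zeta^2/\lmb)}$ in powers of $\lmb^{-1}$. The remainders grow at most exponentially in $\zeta$, so they are harmless. At order $\eps^k\lmb^{3-m}$ we obtain
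\begin{align}
(-\rd_\zeta^2+\zeta^2+k^2-2\beta)Y_{km}&=\mathsf R_{km}, \label{eq:Y}\\
(\rd_\zeta^2-k^2)\Big(X_{km}+\sum_\pm h(\pm\zeta)e^{\mp k\zeta}B^\pm_{km}(0,q)\Big)&=\mathsf R_{km}, \label{eq:X}
\end{align}
for odd and even $k$ respectively. Here $\mathsf R_{km}\in\calS$ involves only the current and the terms with $k'\leq k$, $m'\leq m$, $(k',m')\neq(k,m)$.

Equation \eqref{eq:X} is solved by convolution with $-e^{-k|\zeta|}/2k$. This determines $B_{km}^\pm(0,q)$ and $X_{km}\in\calS$. The operator in \eqref{eq:Y} is invertible on $\calS$ if $k\geq3$. If $k=1$, its kernel and cokernel are spanned by $e^{-\zeta^2/2}(1,\mathsf n)$, which is the unstable mode. Since $\mathsf R_{10}=0$, we have
\[
Y_{10}=\mathsf a(q)\,e^{-\zeta^2/2}(1,\mathsf n).
\]
The solvability condition for $Y_{1,m+1}$ is a linear transport equation on $W$, along $\nabla\tau$, for the kernel component of $Y_{1m}$. We solve it with zero data in the past. The $\mathsf n$-component of $j$ is $-\lmb\Omega^3\mathsf F$ to leading order, so the first of these equations reads
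\[
\brk{\ud\tau,\ud\mathsf a}+\mathsf c_1\mathsf a=\mathsf c_2\mathsf f,
\]
with analytic coefficients and $\mathsf c_2\neq0$. Take $\mathsf f$ to be a bump in $\tau$ times a function constant along $\nabla\tau$. In this way the restriction of $\mathsf a$ to $W\cap\{v=0\}$ can be made any Gevrey function supported in $\{\omega\in\mathcal C\}$.

\pfstep{Step 2. The emitted wave}
The factor $\brk{A,A}-\chi^2$ vanishes on $(1,\mathsf n)$, so only $2\brk{A,\ud\chi}$ contributes to $\mathsf R_{20}$. This gives $\mathsf R_{20}=\Omega^{-1}\mathsf a^2\rd_\zeta e^{-\zeta^2}$, and hence
\begin{equation} \label{eq:emission-coeff}
B^+_{20}(0,q)=-\frac{\mathsf a^2}{4\Omega}\int e^{2\zeta}\rd_\zeta e^{-\zeta^2}\,\ud\zeta=\frac{e\sqrt\pi}{2}\,\frac{\mathsf a^2}{\Omega}.
\end{equation}
On the cone $\{v=0\}$, equation \eqref{eq:transport} says that $r^{5/2}B_{20}^+$ is constant along generators. So \eqref{eq:B-cone} holds for $B=B_{20}^+$ if $\mathsf a$ is $b$ times a suitable positive analytic function. This fixes $\mathsf f$.

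\pfstep{Step 3. The bounds}
We have $\an{e^{k\lmb\psi}}\leq C(k,H)e^{k\lmb\psi}$ for $\psi=\tau,\varphi_\pm$. On the support of $h(\pm\zeta)$ we have $\varphi_\pm\leq\tau-|z|/2$. This gives \eqref{eq:wkb-bounds} for $\tau\leq0$. For $\tau\geq0$, the factors $e^{k\lmb\tau}$ are absorbed by the profiles thanks to \eqref{eq:z-tau}, and $e^{k\lmb\varphi_+}\leq Ce^{c\lmb v}$ by Lemma~\ref{lem:coords}(3).

The same bounds show that the truncation error is $O(\lmb^{-N})$ in $\nrm\cdot_s$ if the sums are long enough. Finally, where $\vartheta(z/\delta)$ is not constant we have $|z|\geq\delta/2$ and $\tau\leq\delta/8$, so all terms are $O(we^{-c\lmb})$ there.
\end{proof}

\section{Proof of the emission estimates} \label{sec:estimates}
We now correct the approximate solution, show that $\Psi$ is negligible away from the wall, and follow $\rho$ to the vertex.

\subsection{The exact local solution}
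The next lemma says that errors grow no faster than the unstable mode itself.

\begin{lemma} \label{lem:linear}
Let $V=(\varrho,Y)$ solve the linearization of the local system at $(\rho^{\mathrm a},\Psi^{\mathrm a})$ with source $f$, where $V$ and $f$ are supported in $J^+(S)$. Then
\[
\nrm V_s+\nrm{\rd V}_s\leq\lmb^C\nrm f_s
\]
for large $\lmb$, with $C$ independent of $N$.
\end{lemma}

\begin{proof}
Up to first order terms, $\calP$ is the wave operator of the metric $\Omega^2\brk{\cdot,\cdot}$. With respect to this metric, let $\bfN$ be the future unit normal to the level sets of $\tau$, and let $\nabla$ be the gradient along them. By Lemma~\ref{lem:coords}, the lapse is $1+O(|z|)$. In the strip we have $\bfN z=0$ and $|\nabla z|=1$.

\pfstep{Step 1. The sharp estimate for $\tau\leq0$}
First suppose that $\rho^{\mathrm a}$ and $\Psi^{\mathrm a}$ are absent. Let $E(\tau)$ be the integral over a level set of $\tau$ of
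\[
\mathbf e[V]=\tfrac12\big(|\bfN V|^2+|\nabla V|^2+\lmb^4z^2|Y|^2+\lmb^2\varrho^2\big).
\]
Integrating the divergence of $\lmb^2z\,\vartheta(z/\delta)|Y|^2\nabla z$ gives the uncertainty inequality
\begin{equation} \label{eq:uncertainty}
\int\lmb^2|Y|^2\leq\int\big(|\nabla Y|^2+\lmb^4z^2|Y|^2\big)+C\int\lmb^2|z||Y|^2 .
\end{equation}
Since $2\lmb^3|z|\leq\lmb^2+\lmb^4z^2$, the left side is $O(E)$ and the last term is $O(E/\lmb)$.

In the energy identity for \eqref{eq:normal-form}, the deformation terms, the terms with $g_4,g_5,g_6$, and the deviation of the lapse from $1$ contribute $O(E)$. The only large term for $Y$ is bounded by
\[
2\lmb^2|Y||\bfN Y|\leq\lmb\big(|\bfN Y|^2+\lmb^2|Y|^2\big).
\]
By \eqref{eq:uncertainty}, its integral is at most $(2\lmb+C)$ times the energy of $Y$. The only large term for $\varrho$ is $\lmb^2|\varrho||\bfN\varrho|$ times the lapse. It is at most $2\lmb$ times the energy density of $\varrho$, provided that we multiply $\lmb^2\varrho^2$ in $\mathbf e$ by a small constant depending on $L$, which we do. Thus
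\begin{equation} \label{eq:sharp}
\frac{\ud}{\ud\tau}E^{1/2}\leq(\lmb+C)E^{1/2}+C\nrm f_{L^2}.
\end{equation}
By \eqref{eq:lin} and \eqref{eq:wkb-bounds}, the terms containing $\rho^{\mathrm a}$ or $\Psi^{\mathrm a}$ add $C\eps\lmb e^{\lmb\tau}$ to this rate. The integral of this over $\tau\leq0$ is $O(\eps)$.

\pfstep{Step 2. The estimate for $\tau\geq0$}
Let $\nu=\lmb/(1+\lmb\tau)$, and replace the term $\lmb^2\varrho^2$ in $\mathbf e$ by $\nu^2|V|^2$. The flux through the cone has the good sign. By \eqref{eq:z-tau},
\[
\lmb^2\leq C(H)\,\nu\,(\lmb^2|z|+\nu).
\]
Hence all terms of size $O(\lmb^2)Y$ in the equation for $Y$ contribute $C(H)\nu E$. By \eqref{eq:wkb-bounds} and \eqref{eq:z-tau}, the terms containing $\Psi^{\mathrm a}$ contribute $o(\nu)E$. As $\int\nu\,\ud\tau\leq\log\lmb$, they all cost only a factor $\lmb^{C(H)}$.

One term remains, namely $2\lmb^2\Omega^{-1}z\rho^{\mathrm a}Y$. To treat it we multiply the energy density by the ghost weight $\exp(-e^{c\lmb v})$, which is bounded above and below in $\calK_{H/\lmb}$. Since $\ud v$ is null, this produces the good term $-c'\lmb e^{c\lmb v}\lmb^4z^2|Y|^2$. The remaining term contributes at most
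\[
C\eps^2\lmb e^{c\lmb v}\lmb^2|z||Y|\,\mathbf e^{1/2}\leq c'\lmb e^{c\lmb v}\lmb^4z^2|Y|^2+C\eps^4\lmb\,\mathbf e .
\]
This is acceptable because $\eps^4\lmb=1$.

\pfstep{Step 3. Tangential derivatives}
Apply Steps 1 and 2 to $Z^\alpha V$, multiply by $c_\alpha^2$, and sum over $|\alpha|\leq n$. The lower order terms are estimated as before, with $\an\cdot$ in place of the absolute value of each coefficient. The large operator $\rd_z^2-\lmb^4z^2+2\lmb^2\beta$ produces no commutator.

The second order terms in $[Z^\alpha,\calP]V$ have the form $\binom\alpha\gamma(Z^\gamma g)\,\rd Z_iZ^{\alpha-\gamma}V$, with $\gamma\neq0$. Put $\alpha'=\alpha-\gamma+e_i$, so that $|\alpha'|\leq|\alpha|$. Then
\[
c_\alpha\binom\alpha\gamma\leq a^{-1}c_\gamma\,c_{\alpha'}\,|\alpha|^{1/2}|\alpha'|^{1/2},\qquad a^{-1}\sum_{\gamma\neq0}c_\gamma|Z^\gamma g|\leq C(L).
\]
So these terms contribute at most $C(L)\sum|\alpha|c_\alpha^2\mathbf e[Z^\alpha V]$. For $C_\ast$ large, this is absorbed by the derivative of the weights $c_\alpha^2$. Gronwall's inequality now bounds the terms with $k=0$ in $\nrm V_s+\nrm{\rd V}_s$.

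\pfstep{Step 4. Normal derivatives}
By \eqref{eq:P}, the equation expresses $\rd_z^2V$ in terms of $f$ and of derivatives of $V$ of order at most two which contain at most one $\rd_z$. The coefficients are polynomially bounded. Induction on $k$ gives the remaining terms, at the cost of a power of $\lmb$.
\end{proof}

By Lemmas~\ref{lem:wkb} and \ref{lem:linear}, the product estimate \eqref{eq:algebra} and the contraction principle, the local system has a smooth solution $(\rho^{\mathrm{loc}},\Psi^{\mathrm{loc}})$ in $\calR$, supported in $J^+(S)$. By uniqueness it does not depend on $N$ or $s$. Taking the expansion long enough, we therefore have
\begin{equation} \label{eq:remainder}
\nrm V_s+\nrm{\rd V}_s\leq\lmb^{-N},\qquad V=(\rho^{\mathrm{loc}}-\rho^{\mathrm a},\Psi^{\mathrm{loc}}-\Psi^{\mathrm a}),
\end{equation}
for any given $N$ and $s$.

\subsection{Localization near the wall}
The bounds above say that tangential frequencies comparable to $\lmb^2$ occur with amplitude at most $e^{-cH\lmb}$. Lower frequencies cannot propagate where the mass is of order $\lmb^2$. The next lemma makes this precise.

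\begin{lemma} \label{lem:local}
There is $c>0$, independent of $H$, such that
\[
|\Psi^{\mathrm{loc}}|\leq\lmb^Ce^{-cH\lmb}\quad\hbox{on }\calR\cap\calK_{H/2\lmb}\cap\{\tau\leq\delta/10,\ |z|\geq\delta/500\}.
\]
\end{lemma}

\begin{proof}
Let $a_0=a(\delta/8)$. For a small $c_1>0$, let $m=\lfloor c_1n\rfloor$ and $\Xi=2m/a_0$, so that $\Xi\leq C(L)c_1\lmb^2$. Fix $(t,y)$ and consider the vector valued function of $z$
\[
\mathbf u(z)=\big(\Xi^{-|\alpha|}Z^\alpha\Psi^{\mathrm{loc}}\big)_{|\alpha|\leq m}.
\]
Since $\binom\alpha\gamma\Xi^{-|\gamma|}\leq a_0^{|\gamma|}/\gamma!$, multiplication by a function $g$ acts on such vectors with norm at most $\sum_{|\gamma|\leq m}c_\gamma|Z^\gamma g|$. Each $Z$ acts as $\Xi$ times a shift, except for the entries of order $m+1$ and $m+2$ that it creates. By \eqref{eq:algebra}, \eqref{eq:wkb-bounds} and \eqref{eq:remainder}, these entries and their $z$-derivatives are bounded by
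\[
\lmb^C\Big(\frac{|\alpha|}{\Xi a_0}\Big)^{|\alpha|}\leq\lmb^C2^{-m}.
\]
The same estimates give $|\mathbf u|\leq\lmb^C$, and show that the nonlinear terms act as a potential of size $O(\lmb^3)$. The current is $O(e^{-c\lmb^2})$ for $|z|\geq\delta/1000$. In this range, \eqref{eq:P} and \eqref{eq:normal-form} therefore give
\[
|\mathbf u''-\lmb^4z^2\mathbf u|\leq C(L)\big(\Xi|\mathbf u'|+\Xi^2|\mathbf u|\big)+o(\lmb^4)|\mathbf u|+\lmb^C2^{-m}.
\]
If $c_1=c_1(L)$ is small, it follows that
\[
(|\mathbf u|^2)''\geq c\lmb^4|\mathbf u|^2-\lmb^C4^{-m}.
\]
Each point in the statement is the midpoint of a $z$-interval of length $cH/\lmb$ on which this inequality holds. By the maximum principle, $|\mathbf u|^2\leq\lmb^C(e^{-cH\lmb}+4^{-m})$ at that point.
\end{proof}

By interpolation with the polynomial bounds in higher Sobolev norms, all derivatives of $\Psi^{\mathrm{loc}}$ satisfy the same bound in a slightly smaller region, with $c/2$ in place of $c$.

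\subsection{Completion of the proof of Proposition~\ref{prop:emission}}
Let $t_1=\delta/20$, and let $\vartheta_1(t)$ be a Gevrey function equal to $1$ for $t\leq t_1/2$ and to $0$ for $t\geq t_1$. By Lemma~\ref{lem:coords}, $t\leq t_1$ implies $\tau<\delta/11$, and $t\geq t_1/2$ implies $\tau\geq\delta/40$. By \eqref{eq:z-tau}, the points of $\calK_{H/\lmb} \cap Q$ with $t_1/2\leq t\leq t_1$ satisfy $z\geq\delta/100$.

On $\calK_{H/\lmb}$ we define $\Psi=\vartheta(200z/\delta)\Psi^{\mathrm{loc}}$ for $t\leq t_1$, and $\Psi=0$ afterwards. We let $\rho$ be the solution of
\[
\Box\rho=\vartheta_1\,\calN(\lmb^2\Omega z+\rho^{\mathrm{loc}},\Psi^{\mathrm{loc}})
\]
which is supported in $J^+(S)$.

\pfstep{Step 1. Proof of (1) and (2)}
The support of $\Psi$ lies in the strip and in $\{t\leq t_1/2\}$. There $\rho=\rho^{\mathrm{loc}}$ and $\Omega z=u$. So each error term in \eqref{eq:red} contains $\Psi^{\mathrm{loc}}$ or $j$, evaluated where $|z|\geq\delta/400$. By Lemma~\ref{lem:local}, statement (2) holds once $H$ is a large multiple of $M$. Statement (1) and the first half of (3) follow from \eqref{eq:wkb-bounds}, \eqref{eq:remainder} and, for $\rho$ at times $t\geq t_1/2$, from the estimates in the next step.

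\pfstep{Step 2. Proof of (3)}
We compare $\rho^{\mathrm a}$ with $\rho_\ast$ for $t_1/2\leq t\leq t_1$. If $x=x_\ast+r\omega_0$, then $\ell_\omega=v-r|\omega-\omega_0|^2/2$. Laplace's method applied to \eqref{eq:rho-star} shows that near the cone
\[
\rho_\ast=\lmb^{1/2}e^{2\lmb\varphi}\big(B_\ast+O(\lmb^{-1})\big),
\]
where $\varphi=\kappa(\omega_0)v+O(v^2)$ and $B_\ast$ is smooth and given by \eqref{eq:B-cone} on $\{v=0\}$. The expansion can be differentiated. Away from the cone, both $\rho_\ast$ and $\rho^{\mathrm a}$ are exponentially small. Since $\varphi_+=\kappa v+O(v^2)$ as well, Lemma~\ref{lem:wkb} gives
\begin{equation} \label{eq:match}
|\Gamma^\alpha(\rho^{\mathrm a}-\rho_\ast)|\leq o(1)\,\lmb^{1/2}e^{c\lmb v}.
\end{equation}
Here $\Gamma$ ranges over the operators $\lmb^{-1}\rd$ and the spatial rotations about $x_\ast$, and $\alpha$ is any fixed multi-index.

The function $\psi=\rho-\vartheta_1\rho^{\mathrm a}-(1-\vartheta_1)\rho_\ast$ vanishes in the far past. By \eqref{eq:remainder} it satisfies
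\[
\Box\psi=-[\Box,\vartheta_1](\rho^{\mathrm a}-\rho_\ast)+O(\lmb^{-N}).
\]
The weight $\mathsf w=1+H-\lmb v$ is a decreasing function of $v$, so it may be inserted in the energy estimate on $\calK_{H/\lmb}$. By \eqref{eq:match} we get $\nrm{\mathsf w^3\rd\Gamma^\alpha\psi}_{L^2_x}=o(\lmb)$ at every time. We apply Sobolev's inequality at scale $\lmb^{-1}$ in the radial variable and at unit scale on $\mathbb S^5$, or on balls of radius $\lmb^{-1}$ if $r\leq\lmb^{-1}$. On $\calK_{M/\lmb}$ this gives
\[
|\rd\psi|\leq o(1)\,\lmb^4(1+\lmb r)^{-5/2}\mathsf w^{-3}\leq o(1)\,\lmb^4(1+\lmb|t-R|)^{-5/2}.
\]
This proves (3). Integrating in time, we also get $\rho-\rho_\ast=o(\lmb^3)$ for $t\geq1$.

\pfstep{Step 3. Proof of (4)}
We have $\Box(\rho-\vartheta_1\rho^{\mathrm a})=-[\Box,\vartheta_1]\rho^{\mathrm a}+O(\lmb^{-N})$. By \eqref{eq:wkb-bounds} and \eqref{eq:remainder}, the right side $f$ satisfies $\nrm{\,|f|_n}_{L^1_tL^2_x}\leq C\lmb$. The fields $Z$ are the Cartesian derivatives $\rd_t,\rd_y$ for $|x_1|\geq1$, so they extend to all of $J^+(S)\cap\calK_{H/\lmb}$.

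We repeat Step 3 of the proof of Lemma~\ref{lem:linear} for the operator $\calP$ alone, with $t$ as the time variable. This bounds $\nrm{\,|\rd\rho|_n}_{L^2_x}$ by $C\lmb$ near the vertex, with a radius $a\geq cH/\lmb$, where $c$ is independent of $H$. There $\rd_1^2\rho=(\rd_t^2-\Delta_y)\rho$, so the remaining derivatives are controlled too. Sobolev's inequality at scale $\lmb^{-1}$ then gives
\[
|\rd^\alpha\rd\rho|\leq C(H)\,\lmb^4\,|\alpha|!\,(C'\lmb/H)^{|\alpha|}\quad\hbox{for }|p-p_\ast|\leq H/4\lmb,\quad|\alpha|\leq n-10,
\]
with $C'$ independent of $H$.

Let $P$ be the Taylor polynomial of $\rho$ at $p_\ast$ of degree $\lfloor n/2\rfloor$. It is a free wave because $\rho$ is. If $H\gg C'M$, then $\rho-P$ and its derivatives are $O(\lmb^C2^{-n/2})=O(\lmb^Ce^{-M\lmb})$ for $|p-p_\ast|\leq M/\lmb$. Moreover, the holomorphic functions $\lmb^{-3}(P-\rho_\ast)(p_\ast+\cdot/\lmb)$ are uniformly bounded on the complex ball of radius $2M$. By Step 2 they tend to zero on a real open set. By Vitali's theorem, they tend to zero on the complex ball of radius $M$. This proves (4), and completes the proof of Proposition~\ref{prop:emission}. \qed

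\end{document}
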